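# Parking on the squares: a proof of the quadratic probing conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** In quadratic probing, a key with hash $x$ takes the first vacant slot among $x,x+1,x+4,x+9,\dots$ in a table of size $n$. We prove the conjecture that the expected insertion cost at load $1-\varepsilon$ is $O(1/\varepsilon)$. The bound holds for every table size and all $\varepsilon\ge n^{-1/3+\eta}$. We also prove that the cost is asymptotically at least $(1+c_0)/\varepsilon$, with $c_0>0$. Thus quadratic probing has the same order of cost as uniform hashing, but a strictly larger constant.

## 1. Introduction

The classical parking procedure was introduced to analyse hashing with linear probing [7, 8]. Occupied slots form long runs, and an insertion at load $1-\varepsilon$ costs about $\frac12(1+\varepsilon^{-2})$ probes.

Nadeau [14] proved a universality theorem for local *bilateral* procedures, in which a blocked car takes the nearest vacant slot on its left or right. For all such procedures, the number of preference words producing a given occupied set is the same. So no rule of this kind reduces clustering.

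Maurer [12] proposed a different remedy in 1968: let the car jump along the squares. In Nadeau's terminology, this procedure is memoryless and shift invariant, but not bilateral. It is now one of the most widely used hash table designs. The conjecture that its insertion cost is $O(1/\varepsilon)$ has remained open; see [6] for the history.

### The model

Fix an integer $\kappa\ge1$ and an integer-valued polynomial $f(j)=(aj^2+bj)/2$, where $a,b\in\mathbb Z$ and $a\neq0$. A *quadratic probe sequence* for $\mathbb Z_n$ is a list of integers $r_0,\dots,r_{\nu-1}$, with $n\le \nu\le\kappa n$, such that

* **(Q1)** $|r_i|\le\kappa i^2$ for $0\le i<n$;
* **(Q2)** $f(j)\in\{r_0,\dots,r_{\kappa j}\}$ whenever $j\ge1$ and $\kappa j<n$.

Examples are $r_i=i^2$, the triangular numbers $r_i=i(i+1)/2$, and the two-sided sequence $0,1,-1,4,-4,\dots$. Offsets of index at least $n$ are arbitrary, so a final scan of the table is allowed.

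Keys have independent uniform hashes in $\mathbb Z_n$. A key with hash $x$ takes the first vacant slot among $x+r_0,x+r_1,\dots$. If there is none, it is discarded at cost $\nu$. For $0\le m<n$, put $\varepsilon=1-m/n$, and let $T$ be the number of probes made by key number $m+1$.

### Previous results

* Kuszmaul and Xi [9] proved $\mathbb ET=O(1)$ up to load $0.089$. Guo, Pettie and Wan [3] raised this to $0.3761$.
* For arbitrary fixed permutations of offsets, Zamir [18] proved $\mathbb ET=O(\varepsilon^{-2}\log n)$. Guo, Pettie and Wan [4] improved this to $1+2\varepsilon^{-2}$.
* The best bound for quadratic probing is due to Hu, Kuszmaul, Liang, Walzer, Yu and Zhou [6]. They proved $\mathbb ET=\varepsilon^{-1-o(1)}$ for prime $n$ and $\varepsilon>1/\sqrt{\log n}$. In [5] they treated random offsets under a different insertion rule.

### New results

**Theorem 1.** For $0<\eta<1/3$ there is a constant $C=C(f,\kappa,\eta)$ such that the following hold for every $n$ and every quadratic probe sequence.

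(a) For every load and every $1\le k\le\lceil\sqrt n\,\rceil$,
$$\mathbb P(T>k)\le C(\varepsilon k)^{-2+\eta}.$$

(b) If $\varepsilon\ge n^{-1/3+\eta}$, then
$$\mathbb ET\le C/\varepsilon .$$

Averaging (b) over the insertions shows that a successful search costs $O(1+\log(1/\varepsilon))$ in the same range. By Yao's theorem [17], this is the optimal order for greedy open addressing.

Uniform hashing and double hashing both cost asymptotically $1/\varepsilon$ per insertion [7, 11]. The usual heuristic for quadratic probing is Knuth's secondary clustering model [7, §6.4], which predicts $1/\varepsilon+\log(1/\varepsilon)+O(1)$. This prediction fails in the leading term.

**Theorem 2.** There is $c_0=c_0(f,\kappa)>0$ such that, whenever $\varepsilon\to0$ and $\varepsilon^2n\to\infty$,
$$\liminf\ \varepsilon\,\mathbb ET\ \ge\ 1+c_0 .$$

We do not determine the exact constant, and we do not claim (b) at loads beyond the stated range.

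### Method

We start from an observation of [6]. After Poissonization, the covariance $\gamma(d)$ of two vacancy indicators at distance $d$ is nonnegative, and $\sum_d\gamma(d)\le1$. The quantity to control is $\sum_{i<j}\gamma(j^2-i^2)$. In [6] it is bounded by the maximal number of representations $d=j^2-i^2$, a divisor function. To remove this loss, we must show that $\gamma$ does not concentrate on integers with many divisors.

The proof has three steps.

1. A tail bound for the insertion cost, with an unknown constant $M$, lets us enclose the vacant set in sparse random sets with finite range of dependence (Section 3).
2. These sets force $\gamma$ to be almost orthogonal to the high-denominator Fourier components of a divisor function (Section 4).
3. This returns the same tail bound with a constant sublinear in $M$. Hence $M$ is bounded (Section 5).

Constants $C$ depend only on $f$, $\kappa$ and any subscripts. They never depend on $n$, on the load, or on the parameters $M$ and $H$ below. Integers denoting slots are read modulo $n$. *Dyadic* numbers are $1,2,4,\dots$.

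## 2. The Poisson model

Let keys arrive as a unit-intensity Poisson process on $\mathbb Z_n\times[0,1]$. A point $(x,s)$ is a key with hash $x$ arriving at time $s$. At time $t$, let $\mathcal N_t$ be the number of arrivals so far, $S_t$ the occupied set, and $V_t$ the vacant set. In this model we write $\varepsilon=1-t$. By translation invariance,
$$v:=\mathbb P(0\in V_t)\ge\varepsilon .$$
Define
$$F_t(k)=\mathbb P(r_0,\dots,r_{k-1}\in S_t).$$

Let $p_j(A)$ be the probability that a set $A$ is fully occupied after exactly $j$ arrivals. It is nondecreasing in $j$, and
$$\mathbb P(A\subseteq S_t)=\mathbb E\,p_{\mathcal N_t}(A). \tag{1}$$
A Poisson variable with integer mean $m$ is at least $m$ with probability at least $1/2$. Therefore
$$\mathbb P(T>k)\le 2F_{m/n}(k). \tag{2}$$

*Adding one arrival either leaves $S_t$ unchanged or adds one slot to it.* To see this, suppose $S\subseteq S'$ and $|S'\setminus S|\le1$, and insert the same key into both tables. Either the key behaves identically in both, or in the smaller table it takes the slot of $S'\setminus S$. In both cases the relation persists.

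It follows that $|S_t\cap A|$ and $\mathcal N_t-|S_t\cap A|$ are both increasing functionals of the arrival process. We use Harris's inequality: increasing square-integrable functionals of a Poisson process have nonnegative covariance [10, Theorem 20.4].

Put
$$\gamma(d)=\operatorname{Cov}(1_{0\in V_t},1_{d\in V_t}),\qquad 
\Gamma(A)=\sum_{x,y\in A,\ x\ne y}\gamma(x-y).$$
Part (i) of the next lemma is from [6], and part (ii) is a version of their tail bound. Part (iii) is the Poisson form of the main estimate of [4]. We include short proofs.

**Lemma 3.** Let $0\le t<1$ and $A\subseteq\mathbb Z_n$.

(i) $\gamma\ge0$ and $\sum_{d\in\mathbb Z_n}\gamma(d)\le1$.

(ii) If $|A|\ge2$, then $\mathbb P(A\subseteq S_t)\le C(1+\Gamma(A))/(\varepsilon|A|)^2$.

(iii) $\mathbb P(A\subseteq S_t)\le\exp(-\varepsilon^2|A|/2)$.

*Proof.* (i) Harris's inequality gives $\gamma\ge0$, and also
$$n\sum_d\gamma(d)=\operatorname{Var}|S_t|\le\operatorname{Cov}(|S_t|,\mathcal N_t)\le\operatorname{Var}\mathcal N_t\le n.$$

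(ii) Write $\Gamma=\Gamma(A)$. Choose two disjoint subsets of $A$ of size $\lfloor|A|/2\rfloor$, and let $N_1,N_2$ count their vacant slots. These variables have a common mean $\mu\ge\varepsilon|A|/3$. Their variances are at most $\mu+\Gamma$, and their covariance is at most $\Gamma$.

Let $\phi(z)=(1-2z/\mu)_+$. By Chebyshev's inequality,
$$\mathbb E\phi(N_i)\le\min(1,\ 4/\mu+4\Gamma/\mu^2).$$
The function $\phi$ is nonincreasing, while $\phi(z)+2z/\mu$ is nondecreasing. As in Newman [15], two applications of Harris's inequality give
$$\operatorname{Cov}(\phi(N_1),\phi(N_2))\le-\frac2\mu\operatorname{Cov}(N_1,\phi(N_2))\le\frac4{\mu^2}\operatorname{Cov}(N_1,N_2).$$
Since $\min(1,x+y)^2\le2x^2+2y$ for $x,y\ge0$, we obtain
$$\mathbb P(A\subseteq S_t)\le\mathbb E[\phi(N_1)\phi(N_2)]\le(32+12\Gamma)/\mu^2 .$$

(iii) Let $P(s)=\mathbb P(A\subseteq S_s)$. Differentiating (1) and applying Harris's inequality gives
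$$sP'(s)=\operatorname{Cov}(1_{A\subseteq S_s},\mathcal N_s)\ge\operatorname{Cov}(1_{A\subseteq S_s},|S_s\cap A|)\ge(1-s)|A|P(s).$$
Thus $P(s)e^{(1-s)^2|A|/2}$ is nondecreasing on $[0,1]$. Its value at $s=1$ is at most $1$. ∎

## 3. Finitely dependent envelopes of the vacant set

Put $k_0=\lceil\sqrt n\,\rceil$. Let $M\ge1$ be the least number such that
$$F_s(k)\le\Big(\frac{M}{(1-s)k}\Big)^{3/2}\qquad(0\le s<1,\ \ 1\le k\le k_0). \tag{3}$$
Trivially $M\le k_0$. Our main task is to prove $M\le C$.

For $J\subseteq\mathbb Z_n$, define the *local table* on $J$ as follows. It receives only the arrivals with hash in $J$, and it discards a key as soon as that key probes outside $J$. Let $S^J_t\subseteq J$ be its occupied set. Then $S_t^{\mathbb Z_n}=S_t$, and
$$J\subseteq J'\quad\Longrightarrow\quad S^J_t\subseteq S^{J'}_t. \tag{4}$$
This follows by induction over the arrivals. If a key takes slot $y$ in the table on $J$, then all its earlier probes are occupied in both tables. So it also reaches $y$ in the table on $J'$, and $y$ is occupied there afterwards.

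Let $B(x,R)$ be the set of slots at cyclic distance at most $R$ from $x$. For integers $\ell\ge1$, define
$$W_\ell=W_\ell(t)=\{x:\ x\notin S_t^{B(x,\ell/2)}\}.$$
These random sets have three properties:

* each has a translation-invariant law;
* $W_1\supseteq W_2\supseteq\dots\supseteq V_t$, by (4);
* if $I$ and $I'$ are at cyclic distance greater than $\ell$, then $W_\ell\cap I$ and $W_\ell\cap I'$ are independent.

**Lemma 4.** For $0\le t<1$, $1\le\ell\le n$ and every $\delta\ge1-t$,
$$\mathbb P(0\in W_\ell)\le\delta+CM^{3/2}\delta^{-1/2}\ell^{-3/4}.$$

*Proof.* We may assume $\delta<1$. Let $L=\lceil\ell/2\rceil$ and $J=\{1,\dots,L\}$. Then $J\subseteq B(x,\ell/2)$ for every $x\in J$. By (4),
$$L\,\mathbb P(0\in W_\ell)\le\mathbb E|J\setminus S^J_t|\le\mathbb E|J\setminus S^J_{1-\delta}|=\delta L+\mathbb ED,$$
where $D$ counts the keys discarded by the table on $J$ up to time $1-\delta$.

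Consider a key with hash $x\in J$, and put $j=\min(x,L+1-x)$. By (Q1), its first $\lceil\sqrt{j/\kappa}\,\rceil\le k_0$ probes lie in $J$. If it is discarded, all those slots were occupied in the local table just before it arrived. They were then occupied in the full table as well. Arrivals are independent of the past, so (3) gives
$$\mathbb ED\le2\sum_{j=1}^L\int_0^{1-\delta}F_s\big(\lceil\sqrt{j/\kappa}\,\rceil\big)\,ds
\le CM^{3/2}L^{1/4}\delta^{-1/2}.$$
Divide by $L$. ∎

## 4. Vacancy covariances and divisor functions

Throughout this section, fix $t<1$, an integer $1\le\Lambda\le n/4$, and a number $H\ge1$ such that
$$\mathbb P(0\in W_\ell)\le H\ell^{-1/2}\qquad(1\le\ell\le\Lambda). \tag{5}$$
Define
$$w_L(d)=\Big(1-\frac{|d-2L|}{L}\Big)_+,\qquad \tau_U(d)=\#\{u:\ U\le u<2U,\ u\mid d\}.$$
The weight $w_L$ is supported on $L<d<3L$. Every integer $d\ge2$ lies in $(4L/3,8L/3]$ for exactly one dyadic $L$, which we call its *scale*. For this $L$ we have $L<d$ and $w_L(d)\ge1/3$.

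The following estimate is the heart of the proof. Its important feature is that the power of $H$ is arbitrarily small.

**Proposition 5.** Let $0<\eta\le1$, let $1\le L\le\Lambda$ be an integer, and let $1\le U\le3\sqrt L$. Then
$$\sum_d w_L(d)\gamma(d)\tau_U(d)\le C_\eta H^{3\eta}(L/\Lambda)^{\eta/8}.$$

Put $\rho_\ell(d)=\mathbb P(0,d\in W_\ell)$. Then $0\le\gamma\le\rho_\ell$. Nesting, independence and (5) give
$$\rho_\ell(d)\le H^2/\ell'\qquad\text{if }\ell'\le\ell\le\Lambda\text{ and }d\notin B(0,\ell'). \tag{6}$$
In particular, $\gamma\le H^2/L$ on the support of $w_L$, because $n\ge4L$.

For a given $L\le\Lambda$, let
$$I=\{1,\dots,L\},\qquad I'=I+2L.$$
These intervals are at cyclic distance greater than $L$. For any function $g$,
$$\sum_{x\in I,\ y\in I'}g(y-x)=L\sum_dw_L(d)g(d). \tag{7}$$

### 4.1 Close pairs are rare

**Lemma 6.** For integers $1\le L\le\ell\le\Lambda$, both
$$\sum_dw_L(d)\rho_\ell(d)\qquad\text{and}\qquad\sum_{|d|\le L}\rho_\ell(d)$$
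are at most $CH^2(L/\ell)^{1/4}$.

*Proof.* Let
$$\Sigma=\max_{1\le j\le\Lambda}\ \sum_{|d|\le j}\rho_j(d).$$
Let $N,N'$ count the points of $W_\ell$ in $I,I'$, and let $Y,Y'$ count the points of $W_L$ in $I,I'$. Then $N\le Y$ and $N'\le Y'$. The variables $Y,Y'$ are independent and identically distributed, and $\mathbb EY^2\le L\Sigma$.

Hölder's inequality with exponents $4,4,2$ gives
$$\mathbb E[NN']\le\mathbb E\big[N^{1/4}N'^{1/4}(YY')^{3/4}\big]\le(\mathbb EN)^{1/2}\,\mathbb E[Y^{3/2}]\le(LH\ell^{-1/2})^{1/2}(L\Sigma)^{3/4}.$$
By (7), this says
$$\sum_dw_L(d)\rho_\ell(d)\le H^{1/2}\Sigma^{3/4}(L/\ell)^{1/4}. \tag{8}$$
Sum (8) over the dyadic scales up to $L$, and bound the terms $d=0,\pm1$ by (5). We get
$$\sum_{|d|\le L}\rho_\ell(d)\le3H\ell^{-1/2}+CH^{1/2}\Sigma^{3/4}(L/\ell)^{1/4}. \tag{9}$$
Taking $L=\ell$ and maximizing yields $\Sigma\le3H+CH^{1/2}\Sigma^{3/4}$. Hence $\Sigma\le CH^2$. Substitute this into (8) and (9). ∎

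### 4.2 Kernels of small operator norm

For a real function $g$ on the integers in $(L,3L)$, let $\|g\|_*$ denote the $\ell^2$ operator norm of the matrix $(g(y-x))_{x\in I,\,y\in I'}$.

The next lemma uses a four-cycle count, as in the theory of quasirandom graphs [1]. The vacant sets in $I$ and $I'$ may be dependent, but they lie inside independent sets. An operator norm bound controls all such subsets at once.

**Lemma 7.** Let $L\le\Lambda$ and $1/L\le\theta\le1$. If $|g|\le1$ and $\|g\|_*\le\theta L$, then
$$\Big|\sum_dw_L(d)\gamma(d)g(d)\Big|\le CH^2(L/\Lambda)^{1/4}\theta^{1/20}.$$

*Proof.* Let $G$ be the random submatrix of $(g(y-x))$ with rows $W_L\cap I$ and columns $W_L\cap I'$. These two sets are independent. Hence $\mathbb E\|G\|^4$ is at most
$$\mathbb E\operatorname{tr}\big((GG^{\mathsf T})^2\big)=\sum_{\substack{x,x'\in I\\ y,y'\in I'}}\rho_L(x-x')\rho_L(y-y')\,g(y-x)g(y'-x)g(y-x')g(y'-x'). \tag{10}$$

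Put $\ell=\lceil\theta^{4/5}L\rceil$, so that $\ell\le\min(L,2\theta^{4/5}L)$. On $|d|<L$, split $\rho_L=\rho^{\rm near}+\rho^{\rm far}$ according to whether $|d|\le\ell$ or $|d|>\ell$. Lemma 6 and (6) give
$$\sum_{|d|<L}\rho_L(d)\le CH^2,\qquad\sum_d\rho^{\rm near}(d)\le CH^2\theta^{1/5},\qquad\sum_d\rho^{\rm far}(d)^2\le\frac{CH^4}{\ell}.$$
Since $|g|\le1$, the terms of (10) with at least one near factor contribute at most $CH^4L^2\theta^{1/5}$.

For the terms with two far factors, fix $x'$ and $y'$. Apart from the bounded factor $g(y'-x')$, the sum over $x,y$ is the bilinear form of the matrix $(g(y-x))$ evaluated on the vectors
$$x\mapsto\rho^{\rm far}(x-x')g(y'-x),\qquad y\mapsto\rho^{\rm far}(y-y')g(y-x').$$
Its absolute value is at most $\theta L\cdot CH^4/\ell\le CH^4\theta^{1/5}$. Summing over $x',y'$, we conclude that
$$\mathbb E\|G\|^4\le CH^4L^2\theta^{1/5}. \tag{11}$$

Now let $N,N'$ count the points of $V_t$ in $I,I'$. By (5) and Lemma 6,
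$$\mathbb EN\le HL\Lambda^{-1/2},\qquad \mathbb EN^2\le CH^2L.$$
Cauchy–Schwarz and Hölder's inequality therefore give
$$\|\sqrt{NN'}\|_{4/3}\le\|N\|_{4/3}\le(\mathbb EN)^{1/2}(\mathbb EN^2)^{1/4}\le CHL^{3/4}\Lambda^{-1/4}. \tag{12}$$
Because $V_t\subseteq W_L$, we always have
$$\Big|\sum_{x\in V_t\cap I,\ y\in V_t\cap I'}g(y-x)\Big|\le\sqrt{NN'}\,\|G\|.$$
Take expectations, and use (7), (11), (12) and Hölder's inequality. This yields
$$\Big|\sum_dw_L(d)\,\mathbb P(0,d\in V_t)\,g(d)\Big|\le CH^2(L/\Lambda)^{1/4}\theta^{1/20}.$$
Finally, $\gamma(d)=\mathbb P(0,d\in V_t)-v^2$. By (5) and (7), the constant term contributes at most
$$v^2\Big|\sum_dw_L(d)g(d)\Big|\le v^2\|g\|_*\le H^2(L/\Lambda)\theta. \qquad∎$$

### 4.3 Decomposing the divisor function

We use two classical facts. The first is the divisor bound $\tau(j)\le C_\delta j^\delta$, valid for every $\delta>0$ [2]. The second is the large sieve inequality [13]. With $e(z)=e^{2\pi iz}$, it states that for complex numbers $\xi_x$ indexed by $L$ consecutive integers,
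$$\sum_{q\le R}\ \sum_{\substack{z\bmod q\\(z,q)=1}}\Big|\sum_x\xi_x\,e(zx/q)\Big|^2\le(L+R^2)\sum_x|\xi_x|^2 .$$

**Lemma 8.** Let $1\le U\le3\sqrt L$. There is a decomposition $\tau_U=\sum_Qg_Q$ into real functions, indexed by dyadic $Q\le6\sqrt L$, such that for every integer $p\ge1$,
$$\|g_Q\|_*\le CL/Q,\qquad\sum_{1\le d\le3L}|g_Q(d)|^p\le C_pLQ.$$

*Proof.* Let $c_q(d)=\sum_{z\bmod q,\,(z,q)=1}e(zd/q)$ be the Ramanujan sum. It is real, and $1_{u\mid d}=u^{-1}\sum_{q\mid u}c_q(d)$. Hence $\tau_U=\sum_Qg_Q$, where
$$g_Q=\sum_{Q\le q<2Q}\lambda_qc_q,\qquad\lambda_q=\sum_{\substack{U\le u<2U\\ q\mid u}}\frac1u\le\frac2q.$$
Only values $Q<2U\le6\sqrt L$ occur.

Expand the bilinear form of $(g_Q(y-x))$ in the characters $e(z(y-x)/q)$. Cauchy–Schwarz and the large sieve, applied on $I$ and on $I'$, give
$$\|g_Q\|_*\le\frac2Q(L+4Q^2)\le CL/Q.$$

The standard formula $c_q(d)=\sum_{s\mid(q,d)}s\,\mu(q/s)$, where $\mu$ is the Möbius function, implies
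$$|g_Q(d)|\le\frac2Q\sum_{s\mid d,\ s<2Q}s\cdot\frac{2Q}s=4\,\#\{s<2Q:\ s\mid d\}.$$
Therefore
$$\sum_{1\le d\le3L}|g_Q(d)|^p\le4^p\sum_{s_1,\dots,s_p<2Q}\frac{3L}{\operatorname{lcm}(s_1,\dots,s_p)}\le C_pL\sum_{j\le(2Q)^p}\frac{\tau(j)^p}j.$$
Since $\tau(j)^p\le C_pj^{1/p}$, the right side is at most $C_pLQ$. ∎

### 4.4 Proof of Proposition 5

Put $\beta=L/\Lambda$ and
$$E_Q=\sum_dw_L(d)\gamma(d)g_Q(d).$$
We bound $E_Q$ in two ways.

*First bound.* The weights $w_L\gamma$ are nonnegative, have total mass at most $1$, and are each at most $H^2/L$. Hölder's inequality and Lemma 8 give, for every integer $p\ge1$,
$$|E_Q|\le\Big(\frac{H^2}L\sum_{1\le d\le3L}|g_Q(d)|^p\Big)^{1/p}\le C_p(H^2Q)^{1/p}. \tag{13}$$

*Second bound.* On $(L,3L)$ write $g_Q=g'+g''$, where $g''=g_Q\,1_{|g_Q|>Q^{1/40}}$. Lemma 8 with $p=122$ gives
$$\sum_dg''(d)^2\le Q^{-3}\sum_{1\le d\le 3L}|g_Q(d)|^{122}\le CL/Q^2. \tag{14}$$
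By Lemma 6 with $\ell=\Lambda$, we have $\sum_dw_L\gamma\le CH^2\beta^{1/4}$. Cauchy–Schwarz then shows that
$$\Big|\sum_dw_L\gamma g''\Big|\le(CH^2\beta^{1/4})^{1/2}\Big(\frac{H^2}L\cdot\frac{CL}{Q^2}\Big)^{1/2}\le CH^2\beta^{1/8}/Q.$$

The operator norm is at most the Hilbert–Schmidt norm, so (14) also gives $\|g''\|_*\le CL/Q$. Thus $\|g'\|_*\le CL/Q$ and $|g'|\le Q^{1/40}$. Apply Lemma 7 to $g'/(CQ^{1/40})$ with $\theta=\min(1,6/Q)$. This is allowed because $Q\le6L$, so $\theta\ge1/L$. Adding the contribution of $g''$, we get
$$|E_Q|\le CH^2\beta^{1/8}Q^{-1/40}. \tag{15}$$

*Interpolation.* Take $p=\lceil80/\eta\rceil$. Multiply (13) raised to the power $1-\eta$ by (15) raised to the power $\eta$. The result is
$$|E_Q|\le C_\eta H^{3\eta}\beta^{\eta/8}Q^{-\eta/80}.$$
Summing over dyadic $Q$ proves the proposition. ∎

## 5. Proof of Theorem 1

**Lemma 9.** Let $0<\eta\le1$, $0\le t<1$ and $1\le k\le k_0$. Put $K=(1-t)k$. Then
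$$F_t(k)\le C_\eta\frac{(K+M)^\eta}{K^2}.$$

*Proof.* Let $h=\lfloor k/(7|a|\kappa)\rfloor$. If $h<|b|+4$, then $K\le k\le C$ and there is nothing to prove. Otherwise set
$$A=\{f(j):\ h<j\le2h\},\qquad\Lambda=3|a|h^2\le k^2/16\le n/4.$$
By (Q2), $A\subseteq\{r_0,\dots,r_{k-1}\}$.

For $\ell\le\Lambda$, the number $\delta=(K+M)/\sqrt\ell$ is at least $1-t$. Lemma 4 with this $\delta$ shows that (5) holds with
$$H=C(K+M).$$

For $h<i<j\le2h$, put $u=j-i$ and $d=|f(j)-f(i)|$. Then
$$2d=u\,|a(i+j)+b|,\qquad h\le|a(i+j)+b|\le5|a|h. \tag{16}$$
In particular $2\le d\le\Lambda$, so $A$ consists of $h$ distinct slots. The sign of $a(i+j)+b$ is that of $a$, so $(d,u)$ determines $(i,j)$.

The integer $u'=u/\gcd(u,2)$ divides $d$, and each value of $u'$ comes from at most two values of $u$. If $d$ has scale $L$, then (16) and $u\le h$ give
$$\frac L{4|a|h}\le u'\le\frac{6L}h,\qquad (u')^2\le uh\le6L.$$
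So there is a set $\mathcal U_L$ of at most $C$ dyadic numbers $U\le3\sqrt L$ with this property: each $d$ of scale $L$ arises from at most $2\sum_{U\in\mathcal U_L}\tau_U(d)$ pairs $(i,j)$.

Recall that $\gamma\ge0$ and that $w_L(d)\ge1/3$ when $d$ has scale $L$. Proposition 5, with $\eta/3$ in place of $\eta$, now gives
$$\Gamma(A)\le C\sum_{\substack{L\le\Lambda\\ L\text{ dyadic}}}\ \sum_{U\in\mathcal U_L}\ \sum_dw_L(d)\gamma(d)\tau_U(d)\le C_\eta H^\eta.$$
The sum over $L$ is geometric, so it costs no logarithm. Since $|A|=h\ge k/C$, Lemma 3(ii) completes the proof. ∎

**Proof of Theorem 1(a).** Apply Lemma 9 with $\eta=1/2$. If $K\ge1$, then
$$K^{3/2}F_t(k)\le C(1+M/K)^{1/2}\le CM^{1/2}.$$
If $K<1$, the left side is at most $1$. The minimality of $M$ in (3) therefore gives $M^{3/2}\le CM^{1/2}$. As $M$ is finite,
$$M\le C. \tag{17}$$
Lemma 9 now gives $F_t(k)\le C_\eta K^{-2+\eta}$ for $K\ge1$. This bound is trivial for $K<1$. Apply (2). ∎

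**Proof of Theorem 1(b).** Since $T\le\kappa n$, we may assume that $n$ is large in terms of $f,\kappa,\eta$. Let $k_1=\lceil\varepsilon^{-2}n^{2\eta}\rceil$, which is at most $n$. We split $\mathbb ET=\sum_{k\ge0}\mathbb P(T>k)$ into three ranges.

The terms with $k\le k_0$ contribute at most $C_\eta/\varepsilon$, by (a) and the trivial bound $1$.

The terms with $k_0<k\le k_1$, if there are any, contribute at most
$$k_1\,\mathbb P(T>k_0)\le C_\eta\,\varepsilon^{-2}n^{2\eta}(\varepsilon\sqrt n)^{-2+\eta}\le C_\eta\,\varepsilon^{-4}n^{-1+3\eta}\le C_\eta/\varepsilon.$$

For the terms with $k>k_1$, we count the distinct slots among the first $k_1$ probes. Put $h=\lfloor k_1/(7|a|\kappa)\rfloor$, which is at least $|b|+4$ for large $n$. By (16), the differences $d=|f(j)-f(i)|$ with $h<i<j\le2h$ lie in $[1,Ch^2]$. This interval contains at most $Ch^2/n\le Ch$ multiples of $n$. Each of them arises from at most $\tau(2d)\le C_\eta n^\eta$ pairs.

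Thus $f(i)\equiv f(j)\pmod n$ has at most $C_\eta hn^\eta$ solutions with $h<i,j\le2h$. By Cauchy–Schwarz and (Q2), the first $k_1$ probes visit at least $k_1n^{-\eta}/C_\eta$ distinct slots. Lemma 3(iii) and (2) give
$$\mathbb P(T>k_1)\le2\exp(-n^\eta/C_\eta).$$
At most $\kappa n$ nonzero terms remain, so they contribute at most $C_\eta$. ∎

## 6. Proof of Theorem 2

The first $1/\varepsilon$ probes lie in a window of length about $\varepsilon^{-2}$. The number of arrivals in this window fluctuates by about $1/\varepsilon$, which is also the order of its expected number of vacancies. We show that these fluctuations cost a constant factor.

All limits below are taken as $\varepsilon\to0$ and $\varepsilon^2n\to\infty$. We first work in the Poisson model at time $t=1-\varepsilon$. Lemma 4 and (17) give
$$\mathbb P(0\in W_\ell(t))\le\varepsilon\big(1+C(\varepsilon^2\ell)^{-3/4}\big)\qquad(1\le\ell\le n). \tag{18}$$
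Taking $\ell=n$ shows that $v\sim\varepsilon$. If $x>0$ is fixed and $\varepsilon k\to x$, then Harris's inequality gives
$$F_t(k)\ge(1-v)^k=e^{-x}+o(1). \tag{19}$$
We will find $c_1=c_1(f,\kappa)>0$ such that
$$F_t(k)\ge(1+c_1)e^{-x}-o(1)\qquad\text{if }1\le x\le2. \tag{20}$$

**Step 1: condition on half the keys.** Colour the arrivals up to time $t$ red or blue, independently and uniformly. Put
$$\pi_y=\mathbb P(y\in V_t\mid\text{red arrivals}),\qquad Z=\sum_{i<k}\pi_{r_i}.$$
Apply Harris's inequality to the blue process, and use $0\le e^{-z}-(1-z)\le z^2$ for $z\in[0,1]$. This gives
$$F_t(k)\ge\mathbb E\prod_{i<k}(1-\pi_{r_i})\ge\mathbb Ee^{-Z}-k\,\mathbb E\pi_0^2. \tag{21}$$

For a functional $X$ of a Poisson process, define $\mathcal RX$ as follows. Keep each point with probability $1/2$, add an independent Poisson process of half the intensity, and take the expected value of $X$ given the original process. The restricted hypercontractivity theorem of Nourdin, Peccati and Yang [16], with exponent $2$ and time $\log2$, states that
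$$\|\mathcal RX\|_3\le\|X\|_2$$
whenever $X$ is nonnegative and does not increase when a point is added.

Apply this to $X=1_{0\in V_t}$, identifying the retained points with the red ones. Then
$$\mathbb E\pi_0^2=\mathbb E[X\,\mathcal RX]\le\|X\|_{3/2}\|X\|_2=v^{7/6}.$$
So the last term of (21) tends to zero.

**Step 2: $Z$ has fluctuations of constant order.** Let $t'=1-\varepsilon/4$. By (18) at time $t'$, we can choose $\ell=\lceil C\varepsilon^{-2}\rceil$, which is eventually at most $n$, such that
$$\mathbb P(0\in W_\ell(t'))\le\varepsilon/2.$$
Let $J=\bigcup_{i<k}B(r_i,\ell/2)$. Since $x\le2$, condition (Q1) gives $|J|\le C\varepsilon^{-2}$.

Put $\delta=t'/t-1$, which is eventually at most $\varepsilon$. Raise the red intensity on $J\times[0,t]$ from $1/2$ to $1/2+\delta$. If $R$ counts the red points in this region, the density of the new law is
$$\mathcal D=(1+2\delta)^Re^{-\delta t|J|},\qquad\text{and}\qquad\mathbb E\mathcal D^2=e^{2\delta^2t|J|}\le C.$$

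Under the new law, a local table inside $J$ at time $t$ is distributed as that local table at time $t'$ under the old law. Since $V_t\subseteq W_\ell(t)$, each slot $r_i$ with $i<k$ is vacant with probability at most $\varepsilon/2$ under the new law. As $\mathcal D$ depends only on the red arrivals, it follows that $\mathbb E[\mathcal DZ]\le k\varepsilon/2$.

On the other hand, $\mathbb EZ=kv\ge k\varepsilon$. Since $x\ge1$, we eventually have
$$\frac13\le\mathbb E[\mathcal D(\mathbb EZ-Z)]\le C\,\big(\mathbb E[(\mathbb EZ-Z)_+^2]\big)^{1/2}.$$
The inequality $e^y\ge1+y+\frac12y_+^2$ now gives
$$\mathbb Ee^{-Z}\ge(1+c_1)e^{-\mathbb EZ}$$
for a constant $c_1>0$. Since $\mathbb EZ\to x$, this and (21) prove (20).

**Step 3: return to a fixed number of keys.** Now let $\varepsilon=1-m/n$, and set
$$1-t=\varepsilon\big(1+(\varepsilon^2n)^{-1/4}\big)\sim\varepsilon.$$
Chebyshev's inequality gives $\mathbb P(\mathcal N_t>m)\le(\varepsilon^2n)^{-1/2}\to0$. For fixed $x>0$ and $k=\lfloor x/\varepsilon\rfloor$, equation (1) therefore gives $\mathbb P(T>k)\ge F_t(k)-o(1)$. By (19), (20) and Fatou's lemma,
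$$\liminf\varepsilon\,\mathbb ET=\liminf\int_0^\infty\mathbb P\big(T>\lfloor x/\varepsilon\rfloor\big)\,dx\ \ge\ 1+c_1(e^{-1}-e^{-2}). \qquad∎$$
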